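# Infinitely many rigid associative 3-spheres in a compact manifold with holonomy $G_2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a closed 7-manifold with a fixed metric of holonomy $G_2$ that contains infinitely many pairwise disjoint, embedded, rigid associative 3-spheres. They lie in infinitely many homology classes, and their number grows at least exponentially with volume. The same manifold contains rigid immersed associatives of superexponentially many diffeomorphism types. All of these persist simultaneously under small changes of the $G_2$-structure.

## 1. Introduction

Let $\phi$ be a $G_2$-structure on a 7-manifold $Y$. An immersed oriented 3-manifold is *associative* if $\phi$ restricts to its volume form. A closed associative is *rigid* if it has no nonzero infinitesimal deformations. Rigid associative homology spheres are the objects that generate the membrane superpotential of Harvey and Moore [HM], and they are central to Joyce's conjectural counting theory [J2].

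We answer the following question: *can a smooth compact manifold with holonomy $G_2$ contain infinitely many such spheres?*

**Previous results.** Braun, Del Zotto, Halverson, Larfors, Morrison and Schäfer-Nameki [BDHLMS] predicted from string dualities that it can. They conjectured that an explicit infinite set of classes in a particular twisted connected sum has associative representatives. Acharya, Braun, Svanes and Valandro [ABSV] found infinitely many non-homologous associative 3-spheres in a singular orbifold $(K3\times T^3)/\mathbb Z_2^2$.

In smooth compact manifolds with holonomy $G_2$, the main constructions are these.

- Joyce [J1] obtained associatives as fixed loci of involutions.
- Corti, Haskins, Nordström and Pacini [CHNP] constructed rigid copies of $S^1\times S^2$.
- Dwivedi, Platt and Walpuski [DPW] constructed associatives in generalised Kummer manifolds.
- Bera [B1] glued asymptotically cylindrical associatives under a transversality hypothesis, obtaining rigid copies of $S^3$, $\mathbb{RP}^3$ and $\mathbb{RP}^3\#\mathbb{RP}^3$.

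For a given metric, each construction guarantees only finitely many associatives. In the gluing constructions, the admissible range of the gluing parameter depends on the associative. To my knowledge, no smooth compact example with infinitely many rigid associative spheres was known.

**New results.**

**Theorem A.** There exist a closed simply connected 7-manifold $Y$, a torsion-free $G_2$-structure $\phi_0$ on $Y$ with holonomy $G_2$, a $C^{10}$-neighbourhood $\mathcal U$ of $\phi_0$ among smooth $G_2$-structures, and a constant $K$ with the following property. For every $\phi\in\mathcal U$, every $n\ge1$ and every word $\mathbf j\in\{1,2\}^n$, there is an embedded rigid $\phi$-associative 3-sphere $\Sigma_{\mathbf j}\subset Y$, and:

1. spheres belonging to distinct words are disjoint;
2. $\operatorname{vol}(\Sigma_{\mathbf j})\le Kn$;
3. any two spheres belonging to words of different lengths have linearly independent classes in $H_3(Y;\mathbb R)$.

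Thus the number of embedded rigid associative spheres of volume at most $\ell$ grows at least exponentially in $\ell$. Only polynomially many homology classes contain a cycle of volume at most $\ell$. So the number of such spheres in a single class is also unbounded.

Call an immersion $\iota$ *simple* if $\iota^{-1}(\iota(y))=\{y\}$ for all $y$ in some nonempty open set. For a connected domain this excludes multiple covers.

**Theorem B.** For the same $Y$ and $\mathcal U$ there is $c>0$ such that, for all $\phi\in\mathcal U$ and all large $\ell$, at least $e^{c\,\ell\log \ell}$ pairwise non-diffeomorphic closed connected 3-manifolds admit simple rigid $\phi$-associative immersions into $Y$ of volume at most $\ell$.

The manifold $Y$ is Kovalev's twisted connected sum of two blow-ups of $\mathbb P^3$. It is not the manifold of [BDHLMS], and we make no claim about their particular classes. Nor do we compute any signed count.

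**Method.** We start from Bera's idea: holomorphic curves in the two building blocks can be glued if their ends match transversally in the K3 surface. Section 3 proves a version in which the required neck length is independent of the number of curves. Section 4 constructs curves that can be assembled, uniformly transversally, along every graph of a certain kind. The sheets of the resulting spheres come arbitrarily close to each other, much closer than the gluing error, so embeddedness needs a separate argument (Section 5).

The overall scheme is modelled on horseshoes and shadowing in dynamics; compare [AA] and, for elliptic equations, [An]. The linear analysis adapts that of [SW] and [B1]. Prescribing tangent directions of the blow-up curve is an idea from [MNS], also used in [B1].

## 2. Preliminaries

### 2.1 The twisted connected sum

Let $X$ be a K3 surface with hyperkähler triple $(\omega_1,\omega_2,\omega_3)$. Put
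$$(\omega^+_1,\omega^+_2,\omega^+_3)=(\omega_1,\omega_2,\omega_3),\qquad(\omega^-_1,\omega^-_2,\omega^-_3)=(\omega_2,\omega_1,-\omega_3).$$
Let $I_\pm$ be the complex structure with Kähler form $\omega_1^\pm$. These two complex structures anticommute. We fix $X$ so that $(X,I_\pm)$ is a smooth quartic in a projective space $\mathbb P^3_\pm$, with hyperplane class $H_\pm=[\omega^\pm_1]$.

Such an $X$ exists. Take primitive vectors $H_\pm$ of square 4 in two different hyperbolic summands of the K3 lattice, and a very general real class $\kappa$ of square 4 orthogonal to both. Surjectivity of the period map gives a triple with classes $(H_+,H_-,\kappa)$, after changing the sign of $\kappa$ if necessary. Then $\operatorname{Pic}(X,I_\pm)=\mathbb ZH_\pm$, so $H_\pm$ is very ample by Saint-Donat's theorem.

Let $B_\pm\subset X$ be the transverse zero set of a quartic form on $\mathbb P^3_\pm$. These curves will be chosen in Section 4. Let $Z_\pm$ be the blow-up of $\mathbb P^3_\pm$ along $B_\pm$. Identify $X$ with its proper transform, which is a fibre of the pencil $Z_\pm\to\mathbb P^1$, and put $V_\pm=Z_\pm\setminus X$. The class $H_\pm+[X]$ is Kähler on $Z_\pm$ and restricts to $[\omega_1^\pm]$. We use two standard theorems, both recalled in [B1, §2].

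**(F1)** ([HHN], [CHNP, §3].) There are a Calabi–Yau structure $(\omega_\pm,\Omega_\pm)$ on $V_\pm$ and a smooth product neighbourhood $\{|z|<1\}\times X$ of $X$ in $Z_\pm$ with the following property. Writing $z=e^{-t-is}$, the structure converges exponentially with all derivatives, as $t\to\infty$, to
$$dt\wedge ds+\omega_1^\pm,\qquad (ds-i\,dt)\wedge(\omega_2^\pm+i\omega_3^\pm).$$

Extend $t$ smoothly from $\{t\ge1\}$ to $V_\pm$, with values in $[0,1]$ elsewhere. Give $Y_\pm=S^1\times V_\pm$ the $G_2$-structure $\phi_\pm=d\theta\wedge\omega_\pm+\operatorname{Re}\Omega_\pm$, where $\theta\in\mathbb R/2\pi\mathbb Z$. Form $Y_T$ by gluing the regions $\{t_\pm<2T-1\}$ along $\{1<t_\pm<2T-1\}$, using the identity of $X$ and
$$t_-=2T-t_+,\qquad \theta_-=s_+,\qquad s_-=\theta_+ .$$

**(F2)** ([K, Theorem 5.34], [CHNP, Theorem 3.12 and §4].) The manifold $Y_T$ is simply connected. There is $\delta>0$ such that, for large $T$, it carries a torsion-free $G_2$-structure $\phi_T$ with holonomy $G_2$ satisfying, for each $k$,
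$$\|\phi_T-\phi_\pm\|_{C^k(\{t_\pm\le 7T/4\})}=O(e^{-\delta T}).$$

The estimate is usually stated relative to the structure obtained by cutting off $\phi_\pm$ near $t_\pm=T$. The form above follows from it and (F1), after decreasing $\delta$.

### 2.2 Tiles

A *tile* is a smooth connected compact complex curve $C\subset Z_\pm$ that meets $X$ transversally in a nonempty set, and for which the evaluation map
$$H^0(C,N_C)\to\bigoplus_{x\in C\cap X}T_xX$$
is injective. Here $N_{C,x}\cong T_xX$ by transversality. We call the points of $C\cap X$ the *ends* of $C$. For $\xi\in H^0(N_C)$ put $|\xi|_X=\max_{x\in C\cap X}|\xi(x)|$.

Since $X$ is anticanonical, Serre duality gives $H^1(N_C)\cong H^0(N_C(-X))^*=0$. So the tiles form a manifold with tangent spaces $H^0(N_C)$.

The submanifold $P_C=S^1\times(C\setminus X)\subset Y_\pm$ is associative. Put $P_C(r)=P_C\cap\{t\le r\}$. Near an end $x$, the curve $C$ is the graph of a smooth map from a $z$-disc to $X$, which depends smoothly on $C$. Hence $P_C$ converges along this end to the cylinder $\mathbb R\times T^2\times\{x\}$, at rate $e^{-t}$ with all derivatives. For $C$ in a compact set of tiles this convergence is uniform, and the $P_C$ have tubular neighbourhoods of uniform radius.

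Fix $\alpha\in(0,1)$. We write $\|\cdot\|_k$ for the $C^{k,\alpha}$ norm, defined as the supremum of the norms on unit balls, and $\|\cdot\|_{k;U}$ for this norm over $U$. Let $D_C$ be the deformation operator of $P_C$, a Dirac operator on its normal bundle [McL].

**(F3)** ([B1, §§4 and 6]; see also [B2].) For $0<\beta<1$, the operator $D_C$ is Fredholm between the spaces with norms $\|e^{-\beta t}u\|_{k+1}$ and $\|e^{-\beta t}u\|_k$. Its kernel is the pull-back of $H^0(N_C)$. Along the end $x$, a section $\xi\in H^0(N_C)$ converges exponentially to $\xi(x)$.

The range of $\beta$ comes from the cross-sections, which are flat square tori of side $2\pi$ with trivial normal bundle. There are therefore no critical rates in $(0,1)$.

**Lemma 1.** Fix a compact set $\mathcal K$ of tiles, $k\ge0$ and $0<\beta<1$. There is a constant $A$ such that the following holds for all large $T$. For every $C\in\mathcal K$ and every normal field $u$ on $P_C(3T/2)$, there is $\xi\in H^0(N_C)$ with
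$$\|u-\xi\|_{k+1;P_C(T)}\le A\Big(e^{\beta T}\|D_Cu\|_{k;P_C(3T/2)}+e^{-\beta T/2}\|u\|_{k+1;P_C(3T/2)}\Big).$$

*Proof.* By (F3), normal fields $u'$ on $P_C$ satisfy
$$\min_{\xi\in H^0(N_C)}\|e^{-\beta t}(u'-\xi)\|_{k+1}\le A\,\|e^{-\beta t}D_Cu'\|_k. \tag{1}$$

We check that $A$ can be chosen locally uniformly in $C$. For $C$ near $C_0$, identify $P_C$ with $P_{C_0}$, preserving $(t,\theta,s)$ far along the ends, and identify the normal bundles. The coefficients of $D_C$ vary continuously on compact sets, and converge uniformly in $C$ to those of the cylindrical operator. So $D_C$ is continuous in operator norm.

A lower bound for $D_{C_0}$ on a closed complement of its kernel therefore persists for nearby $C$. That subspace is also a complement of $\ker D_C$, because $h^0(N_C)$ is locally constant. Hence (1) holds uniformly on $\mathcal K$.

Apply (1) to $u'=\chi u$, where $\chi$ cuts off between $t=3T/2-1$ and $t=3T/2$. The right side is at most a constant times $\|D_Cu\|_k+e^{-3\beta T/2}\|u\|_{k+1}$. Removing the weight on $P_C(T)$ costs a factor $O(e^{\beta T})$. ∎

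## 3. Gluing arbitrarily many tiles

A *configuration* consists of:

- a finite bipartite graph $G$, whose vertices have signs $\pm$ (multiple edges are allowed);
- a tile $C_v\subset Z_\pm$ for each vertex $v$ of sign $\pm$;
- a point $x_e\in X$ for each edge $e$, such that $e\mapsto x_e$ is a bijection from the edges at $v$ to the ends of $C_v$, for every $v$.

Tiles at different vertices may intersect or coincide. The configuration is *$\Lambda$-transverse* if
$$\max_v|\xi_v|_X\le\Lambda\max_{e=vv'}|\xi_v(x_e)-\xi_{v'}(x_e)|\quad\text{for all }(\xi_v)\in\bigoplus_vH^0(N_{C_v}). \tag{2}$$
This is a quantitative form of Bera's hypothesis. It is stated in the supremum norm so that the size of $G$ plays no role.

**Pregluing.** Cut off the graph describing each end of $P_{C_v}$ over $T-2\le t\le T-1$, so that the end becomes exactly cylindrical. Truncate at $t=T$. For each edge $e$, join the two corresponding boundary tori $\{T\}\times T^2\times\{x_e\}$. This gives a closed 3-manifold $P$ and an immersion $\iota:P\to Y_T$.

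Write $P_v\subset P$ for the piece belonging to $v$. For $T\le r\le 7T/4$, let $P_v(r)$ be $P_v$ extended along its necks up to $t=r$, where $t$ is the coordinate on the side of $v$. We identify $P_v(r)$ with $P_{C_v}(r)$.

**Theorem 2.** Fix compact sets $\mathcal K^\pm$ of tiles in $Z_\pm$, and fix $\Lambda$. There are $\delta>0$ and $T_0$ with the following property. Let $T\ge T_0$, and let $\phi$ be a smooth $G_2$-structure on $Y_T$ with $\|\phi-\phi_T\|_{C^{10}}<e^{-T}$. Then for every $\Lambda$-transverse configuration with tiles in $\mathcal K^\pm$, there is a smooth normal field $u$ along $\iota$ such that
$$\|u\|_5\le e^{-\delta T/2}$$
and $\tilde\iota=\exp_\iota u$ is a rigid $\phi$-associative immersion.

*Proof.* Constants implicit in $\lesssim$ and $O(\cdot)$ are independent of $T$, of $\phi$ and of the configuration. Normal bundles and exponential maps are taken with respect to the metric of $\phi_T$.

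*The equation.* Let $\psi=*_\phi\phi$ and $\iota_u=\exp_\iota u$. Orient $P$ by $\iota^*\phi_T$. Define a normal field $\mathfrak F_\iota(u)$ by
$$\langle\mathfrak F_\iota(u)(y),n\rangle=\psi\Big(\tfrac{d}{dr}\big|_{r=0}\exp_{\iota(y)}(u(y)+rn),\ d\iota_ue_1,\ d\iota_ue_2,\ d\iota_ue_3\Big),$$
where $e_1,e_2,e_3$ is an oriented orthonormal basis of $T_yP$. For $C^1$-small $u$, the immersion $\iota_u$ is associative exactly when $\mathfrak F_\iota(u)=0$. For $P_C\subset Y_\pm$, the linearisation of the same expression is $D_C$, up to a constant factor that we absorb into $D_C$.

Choose $\delta\in(0,1/4)$ small enough for (F2), and so that $|\xi-\xi(x)|\lesssim e^{-\delta t}|\xi|_X$ along the ends. On $P_v(7T/4)$, the immersion $\iota$, the metric and $\psi$ differ from the corresponding data for $P_{C_v}\subset Y_\pm$ by $O(e^{-\delta T})$ in $C^{10}$. Identify the two normal bundles there by a fibrewise isometry that is correspondingly close to the identity.

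Write $\mathfrak F_\iota(u)=\mathfrak F_\iota(0)+Du+Q(u)$, with $D$ the linearisation. Then
$$\|\mathfrak F_\iota(0)\|_4\lesssim e^{-\delta T},\qquad \|(D-D_{C_v})u\|_{4;P_v(3T/2)}\lesssim e^{-\delta T}\|u\|_5. \tag{3}$$
The value $\mathfrak F_\iota(u)(y)$ is a function of $y$, $u(y)$ and $\nabla u(y)$, with uniformly bounded derivatives up to order 8. So for small $u,u'$,
$$\|Q(u)-Q(u')\|_4\lesssim(\|u\|_5+\|u'\|_5)\,\|u-u'\|_5. \tag{4}$$
These estimates are local, so they do not involve the size of $G$.

*The linear estimate.* Put $\beta=\delta/10$. Given a normal field $u$, let
$$\rho=e^{\beta T}\|Du\|_4+e^{-\beta T/2}\|u\|_5 .$$
By Lemma 1 and (3), there are $\xi_v\in H^0(N_{C_v})$ with $\|u-\xi_v\|_{5;P_v}\lesssim\rho$. For an edge $e=vv'$, comparing the two approximations on the common torus gives
$$|\xi_v(x_e)-\xi_{v'}(x_e)|\lesssim\rho+e^{-\delta T}\big(|\xi_v|_X+|\xi_{v'}|_X\big).$$
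For large $T$, condition (2) now gives $\max_v|\xi_v|_X\lesssim\rho$. By compactness of $\mathcal K^\pm$ we have $\|\xi_v\|_5\lesssim|\xi_v|_X$, so $\|u\|_5\lesssim\rho$. Absorbing the second term of $\rho$, we obtain
$$\|u\|_5\lesssim e^{\beta T}\|Du\|_4. \tag{5}$$
The operator $D$ is an elliptic differential operator on a closed odd-dimensional manifold, so it has index zero. By (5) it is invertible.

*The solution.* By (3)–(5), the map $u\mapsto-D^{-1}(\mathfrak F_\iota(0)+Q(u))$ sends the ball $\|u\|_5\le e^{-\delta T/2}$ into a ball of radius $O(e^{(\beta-\delta)T})$. Its Lipschitz constant there is $O(e^{(\beta-\delta/2)T})$. For large $T$ it has a fixed point $u$, which is smooth by elliptic regularity.

The linearisation of $\mathfrak F_\iota$ at $u$ differs from $D$ by $O(e^{-\delta T/2})$, so it is invertible by (5). Hence $\tilde\iota$ is rigid. ∎

## 4. Tiles that can be assembled freely

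We use four *types* $j\in\{0,1,2,3\}$ and three *colours* $i\in\{0,1,2\}$. Put
$$J_0=\{0\},\qquad J_1=\{0,1\},\qquad J_2=\{0,2\},\qquad J_3=\{0,1,2\}.$$
A *pattern* is a finite bipartite graph with signed, typed vertices and coloured edges, in which a vertex of type $j$ has exactly one edge of each colour in $J_j$ and no other edges.

**Proposition 3.** There exist curves $B_\pm$, balls $U_0,U_1,U_2\subset X$ with disjoint closures, disjoint compact sets $\mathcal K^\pm_0,\dots,\mathcal K^\pm_3$ of tiles in $Z_\pm$, and a constant $\Lambda$ such that:

**(a)** A tile in $\mathcal K_j^\pm$ has one end in $U_i$ for each $i\in J_j$, and no other ends. It is a fibre of the exceptional divisor if $j=0$, the proper transform of a line if $j=1,2$, and the proper transform of a smooth conic if $j=3$.

**(b)** Every pattern underlies a $\Lambda$-transverse configuration in which $C_v\in\mathcal K_j^\pm$ when $v$ has type $j$, and $x_e\in U_i$ when $e$ has colour $i$.

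**(c)** For each sign, distinct tiles in $\mathcal K_0^\pm\cup\mathcal K_1^\pm\cup\mathcal K_2^\pm$ are disjoint. A nonzero holomorphic normal field on such a tile has no zeros.

**(d)** There are open sets $O'\Subset O\Subset V_+$ such that every tile in $\mathcal K_1^+$ meets $O'$ and no tile in $\mathcal K_3^+$ meets $O$.

The idea is to make the ends of each tile move almost independently of each other. The matching problem then almost splits into one problem for each edge.

*Proof.* We omit the sign when a construction is made on both sides.

**Step 1. Plane curves.** Choose $x_0,x_1,x_2\in X$ such that, in each of $\mathbb P^3_\pm$:

- they span a plane $\Pi=\{h=0\}$ that cuts $X$ in a smooth quartic curve $\Gamma$;
- the lines $R_1=\overline{x_0x_1}$ and $R_2=\overline{x_0x_2}$ are transverse to $X$;
- $H^0(\Gamma,\,2H-2x_0-2x_1-2x_2)=0$.

For each complex structure these conditions are Zariski open in $X^3$. They hold for three general points of a smooth plane section. Indeed $h^0(\Gamma,2H)=6$, and in characteristic zero, double vanishing at a general point imposes two conditions on any space of sections of dimension at least two. So the two sets of admissible triples are open and dense, and they intersect. Let the $U_i$ be small balls about the $x_i$.

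Let $R_3\subset\Pi$ be a general conic through $x_0,x_1,x_2$. By Bertini's theorem it is smooth and transverse to $\Gamma$. Put
$$S_0=\{x_0\},\qquad S_j=(R_j\cap X)\setminus\{x_0,x_1,x_2\}\quad(j=1,2,3).$$
These sets have $1,2,2,5$ points. They are disjoint, because the $R_j$ meet each other only at the $x_i$. Their union $S$ satisfies
$$S\sim4H-2(x_0+x_1+x_2)$$
as a divisor on $\Gamma$. Since $K_\Gamma=H$, Serre duality and the third condition give $H^1(\Gamma,3H-S)=0$. Hence cubic forms, and so also quartic forms, take arbitrary prescribed values on $S$.

**Step 2. Prescribing tangents.** *Given complex lines $\tau_y\subset T_yX$ with $\tau_y\ne T_y\Gamma$, for $y\in S$, there is a quartic form $f$ with the following properties. It is transverse to zero on $X$, it is nonzero at $x_1$ and $x_2$, and its zero curve passes through each $y\in S$ with tangent $\tau_y$.*

The divisor $4H-S$ has degree 6 on a curve of genus 3, so it is base point free. Hence some quartic form $f_0$ has only simple zeros on $\Gamma$, vanishes on $S$, and is nonzero at $x_1,x_2$. By Step 1 there is a cubic form $q$ such that $df_0+q(y)\,dh$ vanishes on $\tau_y$ for every $y\in S$.

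Put $f=f_0+hq-\mu h^4$, where $\mu$ is a regular value of $(f_0+hq)/h^4$ on $X\setminus\Gamma$. Then $f$ is transverse to zero off $\Gamma$ by the choice of $\mu$. It is transverse to zero along $\Gamma$ because $f|_\Gamma$ has simple zeros.

**Step 3. A decoupled linear model.** Choose a point $o\in\mathbb P^3\setminus\Pi$. For $j=1,2,3$, the normal bundle of $R_j$ in $\mathbb P^3$ splits as
$$N_j=N_j'\oplus L_j .$$
Here $N'_j$ is the normal bundle in $\Pi$, and $L_j$ is the normal bundle in the cone over $R_j$ with vertex $o$. Their degrees are $(1,1)$ for the lines and $(4,2)$ for the conic. At $y\in R_j\cap X$ we identify $N_{j,y}=T_yX$, so that $N'_{j,y}=T_y\Gamma$.

To treat $j=0$ in the same way, let $R_0$ be the point $x_0$, which is to be deformed inside $X$. Put $N_0=T_{x_0}X$ and $N_0'=T_{x_0}\Gamma$, and choose a complementary complex line $L_0$.

By the degrees just listed, the evaluation maps
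$$H^0(N_j')\to\bigoplus_{y\in S_j}T_y\Gamma,\qquad H^0(L_j)\to\bigoplus_{i\in J_j}L_{j,x_i} \tag{6}$$
are isomorphisms for all $j$.

We choose $o_\pm$ and $L_0^\pm$ so that
$$L^+_{j,x_i}\oplus L^-_{k,x_i}=T_{x_i}X\qquad\text{whenever } i\in J_j\cap J_k. \tag{7}$$
To do so, fix the minus data. The $I_+$-complex lines that meet a given real 2-plane nontrivially form the smooth image of a circle in $\mathbb P(T_{x_i}X)$, which is a null set. For $j\ge1$, each map $o_+\mapsto L^+_{j,x_i}$ is a submersion. So almost every choice of $o_+$ and $L_0^+$ satisfies (7).

Next choose sections $\nu_j^\pm\in H^0(N_j'^{\pm})$, and define real affine planes
$$F_j^\pm=\nu_j^\pm(x_0)+L^\pm_{j,x_0}\subset T_{x_0}X .$$
By (7), $F_j^+\cap F_k^-$ is a single point $z_{jk}$, which depends real-linearly on the sections $\nu$. Put $E_j^+=\{z_{jk}:0\le k\le3\}$ and $E_k^-=\{z_{jk}:0\le j\le 3\}$. We claim that, for a general choice of the sections,
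$$E^\pm_j\cap F_0^\pm=\emptyset\quad(j\ne0),\qquad z-z'\notin T_{x_0}\Gamma_\pm\quad(z\in E_1^\pm,\ z'\in E_2^\pm). \tag{8}$$

Consider the plus sign; the minus sign is symmetric. As $\nu_j^+$ varies, $F_j^+$ runs through all translates of $L^+_{j,x_0}$. Moving $F_0^+$ does not move $z_{jk}$ for $j\neq0$. So each condition of the first kind fails only on a proper linear subspace of choices.

Moving $F_1^+$ moves $z_{1k}$ through all of $F_k^-$ and fixes $z_{2k'}$. Moreover $L^-_{k,x_0}\ne T_{x_0}\Gamma_+$, since no real 2-plane is invariant under two anticommuting complex structures. So each condition of the second kind also fails only on a proper subspace. This proves the claim.

Fix such sections. Choose $r>0$ so that (8) still holds when each $E_j^\pm$ is replaced by its closed $r$-neighbourhood $\hat E_j^\pm$.

**Step 4. Weak coupling.** For $\tau=(\tau_y)$ as in Step 2, put
$$W_j(\tau)=\{\xi\in H^0(N_j):\xi(y)\in\tau_y\text{ for all }y\in S_j\}.$$
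By (6), this is the graph of a linear map $H^0(L_j)\to H^0(N_j')$ that depends continuously on $\tau$. The map vanishes at $\tau^0$, where $\tau_y^0=L_{j,y}$ for $y\in S_j$.

Let $G$ be a pattern. Consider tuples $\xi=(\xi_v)$, with $\xi_v\in W^\pm_j(\tau)$ when $v$ has sign $\pm$ and type $j$. For an edge $e$ of colour $i$, joining a plus vertex $v$ of type $j$ to a minus vertex $v'$ of type $k$, put
$$(M_\tau\xi)_e=\xi_v(x_i)-\xi_{v'}(x_i),\qquad b_e=\nu_j^+(x_i)-\nu_k^-(x_i).$$
Use supremum norms over vertices and edges.

By (6), $M_{\tau^0}$ is a direct sum, over the edges, of the difference maps $L^+_{j,x_i}\oplus L^-_{k,x_i}\to T_{x_i}X$. By (7), it is invertible with a bound independent of $G$. Identify $W_j(\tau)$ with $H^0(L_j)$ by projection. Then $M_\tau\to M_{\tau^0}$ in operator norm as $\tau\to\tau^0$, uniformly in $G$.

Let $\zeta=-M_\tau^{-1}b$. On an edge of colour 0 as above, $\zeta_v(x_0)+\nu_j^+(x_0)$ equals $z_{jk}$ when $\tau=\tau^0$. We can therefore fix $\tau$ close to $\tau^0$, with $\tau_{x_0}=L_0$, such that:

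- $M_\tau$ is invertible, with a bound independent of $G$;
- $|\zeta_v(x_0)+\nu^+_j(x_0)-z_{jk}|<r/2$ on every edge of colour 0 of every pattern;
- evaluation at the points $x_i$, $i\in J_j$, is injective on each $W_j(\tau)$;
- for $j=1,2$, the two projective lines with directions $\tau_y$, $y\in S_j$, are skew.

The last condition holds on a dense open set of $\tau$.

**Step 5. Exact matching.** Take $f$ from Step 2 for this $\tau$. By Step 1, choose a quartic form $\dot f$ with
$$\dot f(y)=-df_y(\nu_j(y))\qquad(y\in S_j,\ 0\le j\le3).$$
For small real $\epsilon$, the curve $B_\epsilon=X\cap\{f+\epsilon\dot f=0\}$ is cut out transversally.

Let $\mathcal M_j(\epsilon)$ be the set of small deformations $R$ of $R_j$ for which the points of $R\cap X$ near $S_j$ lie on $B_\epsilon$. At $(0,R_j)$, the linearised condition on a displacement $\xi'\in H^0(N_j)$ is $\xi'-\epsilon\nu_j\in W_j(\tau)$. By (6) the defining equations have full rank in $\xi'$. So the implicit function theorem parametrises $\mathcal M_j(\epsilon)$ by a ball in $W_j(\tau)$, smoothly in $\epsilon$.

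Use normal coordinates of the hyperkähler metric at $x_i$; these are common to both signs. We can choose the parametrisation so that, for $i\in J_j$, the point of $R\cap X$ near $x_i$ is
$$p_{j,i}(\epsilon,\xi)=\xi(x_i)+\epsilon\nu_j(x_i)+O(\epsilon^2+|\xi|^2).$$

For a pattern $G$, the matching equations are
$$\Phi(\epsilon,\xi)_e:=p^+_{j,i}(\epsilon,\xi_v)-p^-_{k,i}(\epsilon,\xi_{v'})=0 .$$
The linear part of $\Phi$ is $M_\tau\xi+\epsilon b$. Each component of $\Phi$ is one of finitely many smooth functions of $\epsilon$ and two of the $\xi_v$. So the second derivative of $\Phi$ is bounded in supremum norms, independently of $G$.

The contraction principle now gives, for all small $\epsilon>0$, a solution
$$\xi=\epsilon\zeta+O(\epsilon^2)$$
at which $\partial_\xi\Phi$ has a bounded inverse. The range of $\epsilon$ and all bounds are independent of $G$. At a vertex of sign $\pm$ and type $j$, the solution satisfies
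$$|\xi_v|=O(\epsilon),\qquad p^\pm_{j,0}(\epsilon,\xi_v)\in\epsilon\hat E_j^\pm. \tag{9}$$
Let $\mathcal R^\pm_j\subset\mathcal M^\pm_j(\epsilon)$ be the closure of the set of all $R$ that occur, over all patterns. It is compact, and (9) holds on it.

**Step 6. The tiles.** Take $\epsilon>0$ small enough for the finitely many requirements below, and blow up $B=B_\epsilon$ on each side.

For $j=0$, a point $R\in\mathcal R_0$ lies on $B$. Let $C$ be the exceptional fibre over it. Then $C$ meets $X$ transversally at the single point $R$, and $N_C\cong\mathcal O\oplus\mathcal O(-1)$. Evaluation identifies $H^0(N_C)$ with $T_RB$.

Now let $j\ne0$ and $R\in\mathcal R_j$. At the point with coordinate $\epsilon z$ near $x_0$,
$$f+\epsilon\dot f=\epsilon\,df_{x_0}(z-\nu_0(x_0))+O(\epsilon^2).$$
For $z\in\hat E_j$ this is nonzero, because $\hat E_j$ is compact and disjoint from $F_0$. Also $f$ is nonzero at $x_1$ and $x_2$. So $R$ meets $B$ exactly at its points near $S_j$. Its proper transform $C$ meets $X$ transversally, exactly at the points $p_{j,i}$, $i\in J_j$.

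At a point of $R\cap B$, take local coordinates $(a_1,a_2,a_3)$ in which $R$ is the $a_1$-axis and $B$ is the $a_2$-axis. The blow-up has coordinates $(a_1,a_2,a_3/a_1)$ along $C$. Therefore
$$N_C=\{\text{local sections }\xi\text{ of }N_R:\ \xi(y)\in T_yB\text{ for }y\in R\cap B\}. \tag{10}$$

So for every $j$ we have $H^0(N_C)=T_R\mathcal M_j(\epsilon)$, and evaluation at the ends is the derivative of $(p_{j,i})_{i\in J_j}$. This derivative is injective by Step 4, so $C$ is a tile. Let $\mathcal K_j$ be the compact set of tiles obtained from $\mathcal R_j$. Then (a) holds. The uniform bound on $(\partial_\xi\Phi)^{-1}$ gives (2), which proves (b).

We turn to (c). A line $R\in\mathcal R_j$, $j=1,2$, meets $B$ at two points $y_1,y_2$, and the tangent lines of $B$ there are skew. Writing $N_R=\mathcal O(1)\otimes\mathbb C^2$, these tangents determine a basis $e_1,e_2$ of $\mathbb C^2$. By (10),
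$$N_C=\mathcal O(1)(-y_2)\,e_1\oplus\mathcal O(1)(-y_1)\,e_2\cong\mathcal O^2 .$$
Nonzero sections of $\mathcal O^2$, and of $\mathcal O\oplus\mathcal O(-1)$, have no zeros. For disjointness there are three cases.

*One tile has type 0.* Distinct exceptional fibres are disjoint. The lines in $\mathcal R_1\cup\mathcal R_2$ miss $B$ near $x_0$, so their proper transforms miss these fibres.

*Both have type $j\in\{1,2\}$.* Let the lines be $\overline{y_1y_2}\neq\overline{y_1'y_2'}$, where $y_a,y_a'\in B$ are close to each other. Let $\lambda_a$ be the chord $\overline{y_ay_a'}$, or the tangent line to $B$ if $y_a=y_a'$. For small $\epsilon$, the lines $\lambda_1$ and $\lambda_2$ are skew. If $y_1\ne y_1'$ and $y_2\neq y_2'$, the two given lines are therefore not coplanar. If, say, $y_1=y_1'$, they meet only there. The plane they span contains $\lambda_2$, so it does not contain the tangent line $\lambda_1$. Hence the blow-up separates them.

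*The types are 1 and 2.* Let the lines be $\overline{pp_1}$ and $\overline{p'p_2}$. Here $p_a=x_a+O(\epsilon)$, and $p,p'$ have coordinates $\epsilon z,\epsilon z'$ with $z\in\hat E_1$ and $z'\in\hat E_2$. Using local lifts to $\mathbb C^4$,
$$\det(p,p_1,p',p_2)=\gamma\,\epsilon\,dh_{x_0}(z'-z)+O(\epsilon^2)$$
for a constant $\gamma\neq0$. Since $\ker dh_{x_0}=T_{x_0}\Gamma$, this is nonzero by (8) and the choice of $r$. So the lines are skew.

For (d), take small concentric balls about a point of $R_1^+\setminus(R_3^+\cup X)$, chosen before $\epsilon$. ∎

From now on $B_\pm$ are fixed. We apply Theorem 2 with $\mathcal K^\pm=\bigcup_j\mathcal K^\pm_j$, and keep $\delta$ and $\beta=\delta/10$ from its proof. For each large $T$ and each admissible $\phi$, *every* pattern gives a rigid associative immersion.

## 5. Chains are embedded

For a word $\mathbf j=(j_1,\dots,j_n)\in\{1,2\}^n$, let $G_{\mathbf j}$ be the following path. Vertices are labelled by type and sign, and edges by colour:
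$$0^-\ \overset{0}{\text{---}}\ j_1^+\ \overset{j_1}{\text{---}}\ j_1^-\ \overset{0}{\text{---}}\ j_2^+\ \overset{j_2}{\text{---}}\ j_2^-\ \overset{0}{\text{---}}\ \cdots\ \overset{j_n}{\text{---}}\ j_n^-\ \overset{0}{\text{---}}\ 0^+ .$$
It is a pattern with $2n+2$ vertices and $2n+1$ edges.

**Proposition 4.** For all sufficiently large $T$ and all $\phi$ as in Theorem 2, the associative immersions given by all the patterns $G_{\mathbf j}$ are embeddings with pairwise disjoint images.

*Proof.* Let $G$ be the disjoint union of $G_{\mathbf j}$ over any finite set of words, and let $\tilde\iota:P\to Y_T$ be the union of the immersions. We show that $\tilde\iota$ is injective once $T$ exceeds a bound independent of $G$ and $\phi$. All constants below are independent of $G$, $\phi$ and $T$.

**Step 1. Separation of tiles.** Only tiles of types $0,1,2$ occur. Let $d$ be a Riemannian distance on the manifold of tiles, truncated at 1. By Proposition 3(c) and compactness,
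$$\inf_{P_C}|\xi|\gtrsim\|\xi\|_{1;P_C}\qquad(\xi\in H^0(N_C)). \tag{11}$$
This uses that a nonzero $\xi$ is also nonzero at the ends of $C$.

For two such tiles of the same sign, the minimal distance between them in a fixed smooth metric on $Z_\pm$ satisfies
$$\operatorname{dist}_{Z_\pm}(C,C')\gtrsim d(C,C'). \tag{12}$$
Indeed, if $d(C,C')$ is small, then $C'$ is the normal graph over $C$ of $\xi+O(|\xi|_X^2)$, where $\xi\in H^0(N_C)$ has norm comparable to $d(C,C')$ and has no zeros. If $d(C,C')$ is not small, (12) follows from disjointness and compactness.

The metric of $V_\pm$ dominates a multiple of the metric of $Z_\pm$. So there is $d_0>0$ such that, if $d(C,C')\le d_0$, the two tiles have the same type and $P_{C'}$ is the normal graph over $P_C$ of a field $w_0$ with
$$\inf|w_0|\gtrsim d(C,C'),\qquad\|w_0\|_1\lesssim d(C,C'). \tag{13}$$
The lower bound follows from (12). The upper bound holds along the ends because the graph maps depend smoothly on $C$, and $\partial_t,\partial_s$ extend to smooth vector fields on the $z$-disc.

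**Step 2. Differences of sheets.** For vertices $v,v'$ of the same sign, write $d(v,v')=d(C_v,C_{v'})$. Call the pair *close* if $d(v,v')\le d_0$. Following edges of the same colour from the two vertices of a close pair gives its *neighbouring pairs*. Put
$$\eta=e^{-2\beta T},$$
so that $e^{-\delta T/2}=o(\eta)$. If $d(v,v')<\eta$, then corresponding ends of $C_v$ and $C_{v'}$ are $O(\eta)$ apart. By (12), all neighbouring pairs are then close.

On $P_v(7T/4)$, the map $\tilde\iota$ is $O(e^{-\delta T/2})$-close in $C^5$ to the inclusion of $P_{C_v}(7T/4)$. In particular it is an embedding there. Let $(v,v')$ be close, with $d_0$ small compared with the radius of the tubular neighbourhoods. Then there is a unique small normal field $w=w_{vv'}$ along $\tilde\iota|_{P_v(3T/2)}$ whose graph lies in $\tilde\iota(P_{v'}(7T/4))$. It satisfies
$$\|w-w_0\|_{1;P_v(3T/2)}\lesssim e^{-\delta T/2}. \tag{14}$$
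If a neighbouring pair is close, its field agrees with $w$ on their common part of the neck, by uniqueness.

For a close pair, put $m(v,v')=\|w_{vv'}\|_{1;P_v}$. By (11), (13) and (14), we can fix $c_0\in(0,1)$ such that $\inf|\xi|\ge3c_0\|\xi\|_1$ in (11), and such that, for large $T$,
$$d(v,v')\ge\eta\quad\Longrightarrow\quad\inf_{P_v}|w_{vv'}|\ge c_0\,m(v,v')>0. \tag{15}$$
Call a close pair *bad* if $\inf_{P_v}|w_{vv'}|<c_0\,m(v,v')$.

**Step 3. A bad pair has a neighbouring pair with much larger $m$.** Let $(v,v')$ be bad, and write $m=m(v,v')>0$. By (15), $d(v,v')<\eta$, so the neighbouring pairs are close. We claim that one of them, $(v_1,v_1')$, satisfies
$$m(v_1,v_1')>m/c_0. \tag{16}$$

Suppose not. The set $P_v(3T/2)$ is covered by $P_v$ and its neighbouring pieces, so $\|w\|_{1;P_v(3T/2)}\lesssim m$. By (13) and (14), this norm is also $O(\eta)$.

Both sheets are associative, so $\mathfrak F_{\tilde\iota}(0)=\mathfrak F_{\tilde\iota}(w)=0$. The linearisation of $\mathfrak F_{\tilde\iota}$ differs from $D_{C_v}$ by $O(e^{-\delta T/2})$, and the remainder is quadratic. So on $P_v(3T/2)$,
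$$\|D_{C_v}w\|_0\lesssim\big(e^{-\delta T/2}+\|w\|_1\big)\|w\|_1\lesssim\eta\,m .$$
This bound is proportional to $m$, however small $m$ is. By Lemma 1 there is $\xi\in H^0(N_{C_v})$ with
$$\|w-\xi\|_{1;P_v}\lesssim\big(e^{\beta T}\eta+e^{-\beta T/2}\big)m=o(1)\,m .$$
Hence $\|\xi\|_1\ge(1-o(1))m$, and so $\inf_{P_v}|w|\ge(3c_0-o(1))m$. For large $T$ this contradicts badness, which proves (16).

**Step 4. There are no bad pairs.** Otherwise, since $G$ is finite, choose a bad pair $(v,v')$ with $m$ maximal. Take $(v_1,v_1')$ as in (16). On the torus shared by $P_v$ and $P_{v_1}$,
$$|w_{v_1v_1'}|=|w_{vv'}|\le m<c_0\,m(v_1,v_1').$$
So $(v_1,v_1')$ is bad and has larger $m$, a contradiction.

**Step 5. Injectivity.** Suppose $\tilde\iota(y)=\tilde\iota(y')$ with $y\in P_v$. Comparing $t$-coordinates shows that $y'\in P_{v'}(T+1)$ for a vertex $v'$ of the same sign as $v$. By (12), $d(v,v')\lesssim e^{-\delta T/2}$. So the pair is close and $w_{vv'}(y)=0$. It is not bad, so $m(v,v')=0$.

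Any close pair with $m=0$ has $d<\eta$, by (15). Its neighbouring pairs are therefore close, and their fields vanish on a torus. They are not bad, so they too have $m=0$.

Continuing along the path that contains $v$, we obtain a map from this path to $G$ that sends $v$ to $v'$ and preserves signs, types and colours. It sends the initial vertex $0^-$ to an initial vertex. Reading along the path, it identifies the two paths vertex by vertex, so their words agree. The words in $G$ are distinct, so $v=v'$. Finally $\tilde\iota$ is injective on $P_v(T+1)$, so $y=y'$. ∎

## 6. Proofs of the main theorems

Fix one sufficiently large $T$. Put $Y=Y_T$, $\phi_0=\phi_T$ and
$$\mathcal U=\{\phi:\|\phi-\phi_T\|_{C^{10}}<e^{-T}\}.$$
Every piece $P_v$ has volume $O(T)$. So the volume of the associative given by a pattern is at most a fixed constant times its number of vertices.

Each neck torus carries the two circles $\theta_+=s_-$ and $s_+=\theta_-$. By Proposition 3(a), the pieces are as follows.

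- Type 0 is a solid torus, whose meridian is the $s_\pm$-circle on its own side.
- Types 1 and 2 are copies of $T^2\times[0,1]$. Crossing such a piece preserves each of the two circles up to orientation.
- Type 3 is the product of the $\theta_\pm$-circle with a pair of pants.

### Proof of Theorem A

Let $\Sigma_{\mathbf j}$ be the associative given by $G_{\mathbf j}$. It is rigid by Theorem 2. Proposition 4 gives embeddedness and statement 1, and the volume bound gives statement 2.

The manifold $\Sigma_{\mathbf j}$ consists of two solid tori joined through copies of $T^2\times[0,1]$. The solid tori have opposite signs, so their meridians are the $s_+$-circle and the $\theta_+$-circle. These meet once, so $\Sigma_{\mathbf j}\cong S^3$.

For statement 3 we compute two homological invariants, using the preglued immersion $\iota$. First, $\iota$ meets a K3 fibre $\{(T,\theta,s)\}\times X$ transversally, once for each edge. All intersections have the same sign, since every neck is oriented by $d\theta_+\wedge dt_+\wedge ds_+$. With a suitable orientation of the fibre,
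$$[\Sigma_{\mathbf j}]\cdot[X]=2n+1 .$$

Second, choose a closed 2-form $\sigma$ on $Z_+$ in the class $H_+$ that equals the pull-back of $\omega_1$ on $\{|z|\le e^{-1}\}\times X$. By (F1), the closed form $\operatorname{Re}\Omega_-$ is cohomologous on the end of $V_-$ to $ds_-\wedge\omega_1$. So there is a closed 3-form $\Theta_-$ on $V_-$ that equals $ds_-\wedge\omega_1$ for $t_-\ge1$. Since $s_-=\theta_+$, the forms $d\theta_+\wedge\sigma$ and $\Theta_-$ glue to a closed 3-form $\Theta$ on $Y$.

The form $\Theta$ vanishes on each minus piece, because that piece is the product of $S^1$ with a surface in $V_-$. Its integral over a plus piece is $2\pi\,H_+\cdot C_v$. This is $2\pi$ for a line and $0$ for an exceptional fibre. Hence
$$\int_{\Sigma_{\mathbf j}}\Theta=2\pi n .$$
The vectors $(2n+1,n)$ are pairwise linearly independent, which proves statement 3. ∎

### Proof of Theorem B

Let $n\ge2$, and let $\pi$ be a permutation of $\mathbb Z/n$. Take plus vertices $v_a$ and minus vertices $v_a'$, for $a\in\mathbb Z/n$, all of type 3. Join $v_a$ to $v_a'$, $v'_{a+1}$ and $v'_{\pi(a)}$ by edges of colours $0$, $1$ and $2$ respectively. This gives a connected cubic graph $G_\pi$. Replace the edge of colour 0 at $v_0$ by the path
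$$v_0\ \overset{0}{\text{---}}\ 1^-\ \overset{1}{\text{---}}\ 1^+\ \overset{0}{\text{---}}\ v_0' .$$
The result is a pattern. It gives a rigid associative immersion of a closed connected 3-manifold $P_\pi$, of volume $O(n)$.

Exactly one plus vertex has type 1, and all other plus vertices have type 3. Fix an open set $O''$ with $O'\Subset O''\Subset O$, where $O'$ and $O$ are as in Proposition 3(d). For large $T$, independently of $n$ and $\pi$, the piece of that vertex meets $S^1\times O''$ and no other piece does. Each single piece is embedded, so the immersion is simple.

Absorb the two copies of $T^2\times[0,1]$ into a collar. Then $P_\pi$ is a union of copies of $S^1\times(\text{pair of pants})$ with dual graph $G_\pi$. On every gluing torus, the Seifert fibres from the two sides meet once, so they are not isotopic. Such a system of tori is the canonical torus decomposition of the graph manifold $P_\pi$, which is unique up to isotopy [W]. Hence the diffeomorphism type of $P_\pi$ determines the abstract multigraph $G_\pi$.

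The permutation $\pi$ can be recovered from this multigraph together with the colouring of its $3n$ edges and the choice of $v_0$. So there are at least
$$\frac{n!}{2n\cdot 27^{\,n}}$$
diffeomorphism types among the $P_\pi$. Taking $n$ proportional to $\ell$ proves the theorem. ∎
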